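\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=0.85in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\Hs}{\mathcal H}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\Id}{\mathbf 1}

\title{Subcritical Sharpness for the Vacant Set of the\\ Random Walk Loop Soup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study percolation of the sites of $\Z^d$ that are not visited by the simple random walk loop soup. For $d\geq4$ we prove that connection probabilities decay exponentially at every intensity above the percolation threshold $\alpha_*$, and that $\alpha_*$ is the limit of the thresholds of the soups with long loops removed. For $d=3$ we prove exponential decay at every intensity above $\max\{\alpha_*,1\}$. The main step is to show that, at intensity at least one, the long loops do no more damage than a small amount of independent noise. We obtain this by writing a slightly thinned vacant set as the outcome of a product measurement on a Gaussian state, which turns stochastic domination into an inequality between single-site operators.
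\end{abstract}

\section{Introduction}

\paragraph{Background on Sharp Phase Transitions.}
A percolation phase transition is called (subcritically) sharp if connection probabilities decay rapidly as soon as the parameter is on the non-percolating side of the critical point. For Bernoulli percolation this is the theorem of Menshikov \cite{Men86} and of Aizenman and Barsky \cite{AB87}. For models with polynomially decaying correlations such results are recent. They include level sets of the Gaussian free field \cite{DGRS23}, other strongly correlated Gaussian fields \cite{Mui24}, and the vacant set of random interlacements \cite{DGRST23}. In each case the long-range part of the model is absorbed into a small change of the parameter. For Gaussian fields this is possible because the long-range part has small amplitude. For interlacements it is possible because a large box is crossed by many trajectories, which can be cut and reassembled.

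The loop soup has neither feature. A box of side $n$ meets only of order one loops of diameter $n$, and each of them is a hard, connected obstacle.

\paragraph{The Random Walk Loop Soup.}
Let $d\geq3$. A based loop of length $n\geq2$ is a nearest-neighbour path $(x_1,\dots,x_n)$ in $\Z^d$ with $x_n$ adjacent to $x_1$, and we give it the mass $n^{-1}(2d)^{-n}$. A loop $\ell$ is a based loop up to cyclic shifts, $|\ell|$ is its length, and $\mu$ is the induced measure on loops. The loop soup at intensity $\alpha>0$ is the Poisson process with intensity measure $\alpha\mu$, see \cite{LT07,LeJ11}. In this normalisation $\alpha=1/2$ corresponds to the Gaussian free field and $\alpha=1$ to Wilson's algorithm.

The \emph{vacant set} $\V_\alpha$ is the set of sites that no loop of the soup visits. For $L\geq2$, the \emph{truncated vacant set} $\V^L_\alpha\supset\V_\alpha$ is defined in the same way using only the loops of length at most $L$.

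\paragraph{Percolation Quantities.}
We write $B_r(z)$ for the $\ell^\infty$-ball of radius $r$ about $z$ and $\partial B_r(z)$ for the $\ell^\infty$-sphere, and we omit $z$ if it is the origin. Distances and diameters refer to the $\ell^\infty$-norm, while $|z|$ and $|z|_1$ are the Euclidean and $\ell^1$-norms. Connections are by nearest-neighbour paths.

\begin{definition}[One-arm and percolation functions]
For $\alpha>0$ and $n\geq0$, let
\[
\theta_n(\alpha):=\p(0\con\partial B_n\text{ in }\V_\alpha),\qquad \theta(\alpha):=\lim_{n\to\infty}\theta_n(\alpha).
\]
The functions $\theta^L_n$ and $\theta^L$ are defined likewise for $\V^L_\alpha$.
\end{definition}

\begin{definition}[Critical intensities]
Let
\[
\alpha_*:=\sup\{\alpha\colon\theta(\alpha)>0\},\qquad
\alpha_*^L:=\sup\{\alpha\colon\theta^L(\alpha)>0\},\qquad
\alpha_\infty:=\lim_{L\to\infty}\alpha_*^L.
\]
\end{definition}

The sequence $\alpha_*^L$ is non-increasing, and $\alpha_*\leq\alpha_\infty<\infty$ because the loops of length two alone can prevent percolation.

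\paragraph{Critical Behaviour.}
The closest earlier work is that of Alves and Sapozhnikov \cite{AS19}. They prove decoupling inequalities for $\V_\alpha$, show that $\alpha_*>0$, and establish local uniqueness of large clusters when $\alpha$ is small. The clusters of the loops themselves have received more attention, see for example \cite{CS16,BDKM26} and, for Brownian loops, \cite{Gao26}. We are not aware of a published proof of sharpness for the vacant set in any dimension.

\subsection{Results}

Our main result is the following.

\begin{theorem}[Sharpness of Phase Transition]\label{thm:sharp}
Suppose that $d\geq4$ and $\alpha>\alpha_*$, or that $d=3$ and $\alpha>\max\{\alpha_*,1\}$. Then there exists $c>0$ such that
\[
\theta_n(\alpha)\leq\e^{-cn}\qquad\text{for all }n\geq1.
\]
\end{theorem}

In particular, for $d\geq4$ the threshold for finite expected cluster size equals $\alpha_*$. The exponential order is correct, since the FKG inequality gives $\theta_n(\alpha)\geq\theta_0(\alpha)^{n+1}$.

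The proof rests on three further theorems. The first compares long loops with independent noise. For $h\geq0$, let $\Hs_h$ be a random set, independent of everything else, that contains each site independently with probability $\e^{-h}$. We call the sites outside $\Hs_h$ \emph{holes}.

\begin{theorem}[Long Loop Bound]\label{thm:long}
Let $d\geq3$ and $k\in\mathbb N$, and let $L$ be sufficiently large in terms of $d$ and $k$. Let $Q\subset D\subset\Z^d$ with $Q$ finite. Let $X$ be the subset of $Q$ left vacant by the loops in $D$ of length at most $L$ at intensity $1$. Independently, let $Y$ be the subset of $Q$ left vacant by the loops in $D$ of length greater than $L$ at intensity $k$. Then for every increasing $f\colon2^Q\to[0,1]$,
\[
\E\left[f(X\cap Y)\right]\geq\E\left[f(X\cap\Hs_{L^{-1/21}})\right]-|Q|\exp\left(-L^{1/21}\right).
\]
\end{theorem}

The second shows that long loops do not shift the critical intensity, provided that it lies in the range covered by Theorem~\ref{thm:long}.

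\begin{theorem}[Locality of the Critical Intensity]\label{thm:local}
Let $d\geq3$. If $\alpha_\infty>1$, then $\alpha_*=\alpha_\infty$.
\end{theorem}

The third verifies this proviso for $d\geq 4$.

\begin{theorem}[Critical Intensity Lower Bound]\label{thm:lower}
If $d\geq4$, then $\alpha_*>1$.
\end{theorem}

\paragraph{Discussion.}
For $d=3$ our result falls short of full sharpness. It would be complete if one knew that $\alpha_*\geq1$. We expect this to hold, since $\V_1$ has density about $0.66$ in $\Z^3$, but we have not proven it. We also do not address the conjecture of \cite{AS19} that local uniqueness holds for all $\alpha<\alpha_*$.

The main novelty is Theorem~\ref{thm:long}. Let $G$ be the Green function. If $G-I$ were positive semi-definite, then $\V_1$ would be a Bernoulli percolation in a Gaussian environment, and long loops would be a small perturbation of that environment. This is not the case, and indeed the occupied set has no isolated sites. We replace the environment by a Gaussian state with one position and one momentum operator at each site. Each of the two accounts for half a unit of intensity, which explains the condition $\alpha\geq1$, and the bipartiteness of $\Z^d$ makes them compatible. The determinant formula for such measurements is familiar from Gaussian boson sampling \cite{QAK18}, and links between loop soups and Fock space are discussed in \cite{LeJ11}. We have not seen them used to obtain stochastic domination.

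The proof of Theorem~\ref{thm:local} follows the plan of Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS23}. If disconnection is very unlikely at some large scale, we glue clusters by the sprinkling argument of Benjamini and Tassion \cite{BT17}. Otherwise we interpolate to a truncated model. For the truncated model we use the method of Duminil-Copin, Raoufi and Tassion \cite{DRT19}. Theorem~\ref{thm:lower} adapts Kesten's second moment argument for oriented percolation, see \cite{CD83}.

\subsection{Overview of the Paper}
Section~\ref{sec:prelim} collects the standard tools that we need. Section~\ref{sec:long} constructs the operator representation and proves Theorem~\ref{thm:long}. In Section~\ref{sec:perc} we use it to prove Theorem~\ref{thm:local}. Section~\ref{sec:lower}, which is independent of these two, proves Theorem~\ref{thm:lower}. Theorem~\ref{thm:sharp} is deduced in Section~\ref{sec:decay}.

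\subsection{Preliminaries}\label{sec:prelim}

Constants $c,C\in(0,\infty)$ may change from line to line. They may depend on $d$ and on intensities that have been fixed, but not on length scales unless we say so.

\paragraph{Obstacle models.}
An \emph{obstacle model} is a countable family of finite sets $o\subset\Z^d$, each present independently with probability $1-\e^{-\lambda_o}$. We call $\lambda_o$ the rate of $o$. Our obstacles are traces of loops and single sites. We couple all the sets $\V_\alpha$ and $\V_\alpha^L$ by giving each loop $\ell$ an independent exponential label with rate $\mu(\ell)\leq1$, and declaring it present at level $\alpha$ if its label is at most $\alpha$. The loop of length two on $\{x,x+e_1\}$ has mass $1/(4d^2)$ and covers $x$. Writing $\succeq$ for stochastic domination, we therefore have
\begin{equation}\label{eq:dimer}
\V^L_\alpha\cap\Hs_h\succeq\V^L_{\alpha+4d^2h}.
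\end{equation}

\paragraph{Determinant formula.}
For $D\subset\Z^d$, let $P_D$ be the transition matrix of the simple random walk killed on leaving $D$. For $\rho\in(0,1]$ let $G_\rho:=\sum_{n\geq0}\rho^nP_D^n$. For finite $K\subset D$ we have (see \cite{LeJ11})
\begin{equation}\label{eq:det}
\sum_{\ell\subset D\colon\ell\cap K\neq\emptyset}\rho^{|\ell|}\mu(\ell)=\log\det\left((G_\rho)_K\right),
\end{equation}
where the subscript $K$ denotes the principal submatrix.

\paragraph{FKG inequality.}
In an obstacle model, two events that are both increasing, or both decreasing, in the vacant set are positively correlated.

\paragraph{Raising the rates.}
Let $A$ be increasing in the vacant set and depend on finitely many obstacles. If all the rates are multiplied by $1+\delta$ with $\delta\in[0,1]$, then the probability $\varphi$ of $A$ becomes at most
\begin{equation}\label{eq:raise}
\varphi^{1+\delta}\leq\varphi-\delta\varphi(1-\varphi).
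\end{equation}
This is \cite[Theorem~2.38]{Gri99}, whose proof treats one coordinate at a time and does not need their parameters to be equal.

\paragraph{Deleting obstacles.}
The following is a one-sided concentration inequality of the kind introduced by Talagrand \cite{Tal95}.

\begin{lemma}\label{lem:delete}
Let finitely many obstacles be present with probabilities $p_o$ under $\p$ and $p_o'\geq\vartheta p_o$ under $\p'$, where $\vartheta>1$. Let $A$ be an event that is stable under deleting obstacles, and let $\Delta$ be the least number of deletions needed to reach $A$. Then $\E[\vartheta^\Delta]\leq1/\p'(A)$.
\end{lemma}

\begin{proof}
We use induction on the number of obstacles, and may assume that $\p'(A)>0$. Let $p,p'$ be the parameters of the last obstacle, and let $b_0\geq b_1$ be the $\p'$-probabilities of $A$ given that it is absent and present respectively. With $t=\max\{b_1/b_0,1/\vartheta\}$, the induction hypothesis gives
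\[
\E[\vartheta^\Delta]\leq\frac{1-p}{b_0}+p\min\left\{\frac1{b_1},\frac\vartheta{b_0}\right\}=\frac{1+p(1-t)/t}{b_0}\leq\frac{1+p'(1-t)}{b_0}.
\]
The claim follows because $\p'(A)\leq b_0(1-p'(1-t))$.
\end{proof}

\section{Long Loop Proofs}\label{sec:long}

In this section we prove Theorem~\ref{thm:long}. The loops meeting $Q$ have finite total mass, so by exhaustion it is enough to treat finite $D$. We assume throughout the section that $D$ is finite.

\subsection{Operator Preliminaries}

Let $\Psi$ be a unit vector in $L^2(\R^D)=\bigotimes_{x\in D}L^2(\R)$. For each $x\in Q$ let $F_x$ be an operator acting on the factor $x$ with $0\leq F_x\leq I$. Operators on different factors commute, and so
\[
\p(Z(F)=K):=\Big\langle\Psi,\prod_{x\in K}F_x\prod_{x\in Q\setminus K}(I-F_x)\Psi\Big\rangle
\]
defines a random subset $Z(F)$ of $Q$. Its law is determined by
\begin{equation}\label{eq:incl}
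\p(K\subset Z(F))=\Big\langle\Psi,\prod_{x\in K}F_x\Psi\Big\rangle.
\end{equation}

\begin{lemma}\label{lem:mono}
If $0\leq F'_x\leq F_x\leq I$ for all $x\in Q$, then there is a coupling in which $Z(F')\subset Z(F)$ and $\p(Z(F')\neq Z(F))\leq\sum_{x\in Q}\|F_x-F'_x\|$.
\end{lemma}

\begin{proof}
The operators $E_x^1=F_x'$, $E_x^2=F_x-F_x'$ and $E_x^3=I-F_x$ are non-negative and sum to $I$. Hence $j\mapsto\langle\Psi,\prod_xE_x^{j_x}\Psi\rangle$ is a probability distribution on $\{1,2,3\}^Q$. Take $Z(F')=\{x\colon j_x=1\}$ and $Z(F)=\{x\colon j_x\leq2\}$.
\end{proof}

Note that $F_x$ and $F_x'$ need not commute with each other.

On $L^2(\R)$ let $\mathsf q$ be multiplication by the variable $y$ and let $\mathsf p=-i\,\mathrm d/\mathrm dy$. For $s=(s_1,s_2)\in\R^2$ define the displaced number operator
\[
N_s:=\tfrac12\left((\mathsf q+s_1)^2+(\mathsf p+s_2)^2-1\right).
\]
Its spectrum is $\{0,1,2,\dots\}$, and for each $s$ there is a unitary operator that conjugates $N_{s'}$ to $N_{s+s'}$ for all $s'$. We use two standard expansions of $\eta^{N_s}$ for $\eta\in(0,1)$, both of which can be found in \cite{CG69}.
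\begin{itemize}
\item (Symmetric ordering, or Mehler's formula.) Let $\tau=\frac{1-\eta}{1+\eta}$, and let $a,b$ be independent centred Gaussian variables with variance $2\tau$. Then
\begin{equation}\label{eq:mehler}
\eta^{N_s}=(1+\tau)\,\E\left[\e^{i(as_1+bs_2)}\,\e^{i(a\mathsf q+b\mathsf p)}\right].
\end{equation}
\item (Normal ordering.) Let $v_z=\sum_{j\geq0}z^jh_j/\sqrt{j!}$ for $z\in\mathbb C$, where the $h_j$ are the Hermite functions. These vectors span a dense subspace, and with $\sigma=(s_1+is_2)/\sqrt2$,
\begin{equation}\label{eq:normal}
\langle v_w,\eta^{N_s}v_z\rangle=\exp\left(\bar wz-(1-\eta)\overline{(w+\sigma)}(z+\sigma)\right).
\end{equation}
\end{itemize}

\begin{lemma}\label{lem:shift}
For $0<\eta'<\eta<1$ and $s,s'\in\R^2$,
\[
\eta^{N_{s+s'}}\geq\exp\left(-\frac{|s'|^2}{2(\eta-\eta')}\right)(\eta')^{N_s}.
\]
\end{lemma}

\begin{proof}
By conjugation we may take $s=0$. Let $\sigma$ correspond to $s'$, and set $\zeta=(1-\eta)\sigma/(\eta-\eta')$. Completing the square in \eqref{eq:normal} gives
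\[
\langle v_w,\eta^{N_{s'}}v_z\rangle=\kappa\,\e^{\eta'\bar wz}\,\e^{(\eta-\eta')\overline{(w-\zeta)}(z-\zeta)},\qquad
\kappa=\exp\left(-\frac{(1-\eta)(1-\eta')|\sigma|^2}{\eta-\eta'}\right).
\]
Expand the last exponential factor of the kernel as a power series. Every resulting term is a positive semi-definite kernel, and the first is $\kappa\,\e^{\eta'\bar wz}=\kappa\langle v_w,(\eta')^{N_0}v_z\rangle$. Thus $\eta^{N_{s'}}\geq\kappa(\eta')^{N_0}$, and $|\sigma|^2=|s'|^2/2$ gives the result.
\end{proof}

\subsection{Representation of the Vacant Set}

Fix $\rho,\eta\in(0,1)$, and let $\tau$ be as in \eqref{eq:mehler}. The matrix $P_D$ is symmetric with spectrum in $(-1,1)$, so
\[
M:=G_\rho-\tfrac12I=\tfrac12(I+\rho P_D)(I-\rho P_D)^{-1}
\]
is positive definite. Let $S$ be the diagonal matrix with entries $(-1)^{|x|_1}$. Since $\Z^d$ is bipartite we have $SP_DS=-P_D$, and therefore
\begin{equation}\label{eq:dual}
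\tfrac14M^{-1}=SMS.
\end{equation}
From now on $\Psi(y)$ is the unit vector proportional to $\exp(-y\cdot M^{-1}y/4)$. For a positive semi-definite matrix $\Sigma$, a \emph{$\Sigma$-shift} is a random field $s\colon D\to\R^2$ whose two components are independent centred Gaussian fields with covariances $\Sigma$ and $S\Sigma S$. The matrices
\[
\Sigma:=(\tau^{-1}-1)M,\qquad
\Sigma':=\tau^{-1}(\rho^{-1}G_1-G_\rho)=\frac{1-\rho}{\tau\rho}\,G_1G_\rho
\]
are positive semi-definite. Let $s$ be a $\Sigma$-shift and let $s'$ be an independent $\Sigma'$-shift.

\begin{lemma}\label{lem:rep}
For every $K\subset Q$,
\begin{align}
\E\Big\langle\Psi,\prod_{x\in K}\eta^{N_{s_x}}\Psi\Big\rangle&=\frac{(1+\eta)^{-|K|}}{\det((G_\rho)_K)},\label{eq:rep1}\\
\E\Big\langle\Psi,\prod_{x\in K}\eta^{N_{s_x+s'_x}}\Psi\Big\rangle&=\frac{\rho^{|K|}(1+\eta)^{-|K|}}{\det((G_1)_K)},\label{eq:rep2}
\end{align}
where the operator indexed by $x$ acts on the factor $x$.
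\end{lemma}

\begin{proof}
For $a,b\in\R^D$, a Gaussian integral and \eqref{eq:dual} give
\[
\langle\Psi,\e^{i(a\cdot\mathsf q+b\cdot\mathsf p)}\Psi\rangle=\int\Psi(y-\tfrac b2)\Psi(y+\tfrac b2)\e^{ia\cdot y}\dd y=\exp\left(-\tfrac12a\cdot Ma-\tfrac12b\cdot SMSb\right).
\]
Insert \eqref{eq:mehler} for each $x\in K$. Averaging over a $\Sigma''$-shift replaces $M$ by $M+\Sigma''$ in the last expression. Conjugation by $S$ preserves principal minors, so averaging over $a$ and $b$ then gives
\[
(1+\tau)^{|K|}\det\left(I+2\tau(M+\Sigma'')_K\right)^{-1}.
\]
The matrix $I+2\tau(M+\Sigma'')$ equals $2G_\rho$ for $\Sigma''=\Sigma$ and $2\rho^{-1}G_1$ for $\Sigma''=\Sigma+\Sigma'$. Finally, $(1+\tau)/2=1/(1+\eta)$.
\end{proof}

\subsection{Domination by Holes}

Let $U$ and $W$ be the subsets of $Q$ left vacant by independent soups of loops in $D$ with rates $\rho^{|\ell|}\mu(\ell)$ and $(1-\rho^{|\ell|})\mu(\ell)$ respectively. By \eqref{eq:det}, the right-hand sides of \eqref{eq:rep1} and \eqref{eq:rep2} are the inclusion probabilities of independent thinnings of $U$ and of $U\cap W$.

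\begin{proposition}\label{prop:mass}
Let $\eta$ be sufficiently small in terms of $d$, and let $\rho=1-\eta^{10}$. For every increasing $f\colon2^Q\to[0,1]$,
\[
\E[f(U\cap W)]\geq\E[f(U\cap\Hs_{3\eta})]-|Q|\e^{-c/\eta}.
\]
\end{proposition}

\begin{proof}
Let $q=\e^{-\eta/2}(1-\eta)$. Given $s$ and $s'$, consider the operators
\[
F_x=\eta^{N_{s_x+s'_x}},\qquad F'_x=q\,\eta^{N_{s_x}}\Id_{\{N_{s_x}\leq1/\eta\}},\qquad F''_x=q\,\eta^{N_{s_x}}.
\]
After averaging over the shifts, \eqref{eq:incl} and Lemma~\ref{lem:rep} show that $Z(F)$ is distributed as a thinning of $U\cap W$. They also show that $Z(F'')$ is distributed as the thinning of $U$ with retention probability $q/(1+\eta)\geq\e^{-3\eta}$. Hence
\begin{equation}\label{eq:ends}
U\cap W\succeq Z(F),\qquad Z(F'')\succeq U\cap\Hs_{3\eta}.
\end{equation}

Since $d\geq3$ we have $P_D^n(x,x)\leq C(n+1)^{-3/2}$, and so
\[
\Sigma'(x,x)=\frac1{\tau\rho}\sum_{n\geq0}(1-\rho^{n+1})P_D^n(x,x)\leq C\sum_{n\geq1}\min\{1,n\eta^{10}\}\,n^{-3/2}\leq C\eta^5.
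\]
Therefore $\max_{x\in Q}|s'_x|^2\leq\eta^4$ outside an event of probability at most $|Q|\e^{-c/\eta}$. When this bound holds, apply Lemma~\ref{lem:shift} with $\eta'=\eta-\eta^3$. Since $(1-\eta^2)^j\geq1-\eta$ for integers $0\le j\leq1/\eta$, we get
\[
F_x\geq\e^{-\eta/2}(\eta')^{N_{s_x}}\geq F'_x.
\]
We always have $F'_x\leq F''_x$ and $\|F''_x-F'_x\|\leq\eta^{1/\eta}$. Two applications of Lemma~\ref{lem:mono}, conditionally on the shifts, now give
\[
\E[f(Z(F))]\geq\E[f(Z(F''))]-|Q|\e^{-c/\eta}-|Q|\eta^{1/\eta}.
\]
Together with \eqref{eq:ends}, this proves the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Take $\eta=L^{-1/20}$, so that $\rho^L\leq\exp(-L^{1/2})$. Let $W_1,\dots,W_{2k}$ be independent copies of $W$. In the set $U\cap W_1\cap\dots\cap W_{2k}$ every loop has rate at least $\mu(\ell)$, and every loop longer than $L$ has rate at least $k\mu(\ell)$. This set is therefore dominated by $X\cap Y$. We apply Proposition~\ref{prop:mass} to each pair $(U,W_i)$ in turn, conditionally on all the other sets, and obtain
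\[
\E[f(X\cap Y)]\geq\E[f(U\cap\Hs_{6k\eta})]-2k|Q|\e^{-c/\eta}.
\]
We can couple so that $U\supset X$ unless the soup defining $U$ has a loop longer than $L$ that meets $Q$. This has probability at most $C|Q|\rho^L$. For large $L$ we have $6k\eta\leq L^{-1/21}$, and the two errors sum to at most $|Q|\exp(-L^{1/21})$.
\end{proof}

\section{Percolation Proofs}\label{sec:perc}

In this section we prove Theorem~\ref{thm:local}. We fix $1<\alpha_0<\alpha_1<\alpha_\infty$ and aim to show that $\alpha_*\geq\alpha_0$.

Let $\alpha\in[1,\alpha_1]$ and let $A$ be an increasing event that depends on a finite set $Q$. We apply Theorem~\ref{thm:long} with $D=\Z^d$, conditionally on the remaining intensity $\alpha-1$ of short loops, and then use \eqref{eq:dimer}. For large $L$ this gives
\begin{align}
\p(\V_\alpha\in A)&\geq\p(\V_\alpha^L\cap\Hs_{L^{-1/21}}\in A)-|Q|\exp(-L^{1/21})\label{eq:tr1}\\
&\geq\p(\V^L_{\alpha+4d^2L^{-1/21}}\in A)-|Q|\exp(-L^{1/21}).\label{eq:tr2}
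\end{align}

Let $n(r):=\lceil\exp(\log^3r)\rceil$. We say that the pair $(r,\alpha)$ is \emph{crossing} if
\[
\p\left(B_r\ncon\partial B_{n(r)}\text{ in }\V_\alpha\right)\leq n(r)^{-2d}.
\]
Section~\ref{sec:glue} treats the case in which $(r,\alpha_0)$ is crossing for infinitely many $r$, and Section~\ref{sec:interp} treats the opposite case. Both need a polynomial lower bound on the two-point function.

\subsection{Two-Point Lower Bound}

The following reflection argument is standard, see for example \cite{Cer15}.

\begin{lemma}\label{lem:two}
There exists $C_0$ such that $\p(x\con y\text{ in }\V_{\alpha_1}\cap B_{2r})\geq r^{-C_0}$ for all $r\geq2$ and $x,y\in B_r$.
\end{lemma}

\begin{proof}
Fix $\alpha_2\in(\alpha_1,\alpha_\infty)$. The set $\V^L_{\alpha_2}$ percolates and has range of dependence at most $L$. Counting paths of $L$-boxes therefore shows that it connects $B_L$ to $\partial B_{2L}$ with probability at least $c(d)>0$. By \eqref{eq:tr2}, the set $\V_{\alpha_1}$ does so with probability at least $c(d)/2$ when $L$ is large. Thus $\theta_L(\alpha_1)\geq cL^{-d}$ for all $L\geq1$.

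Let $e$ be a unit lattice vector. By symmetry there is a site $w$ with $w\cdot e=L$ that is connected to $0$ in $\V_{\alpha_1}\cap B_L$ with probability at least $cL^{-2d}$. We reflect in the hyperplane $\{x\cdot e=L\}$ and use the FKG inequality. This shows that $0$ and $2Le$ are connected within $B_L\cup B_L(2Le)$ with probability at least $cL^{-4d}$. We can go from $x$ to $y$ inside $B_r$ by at most $d$ such displacements, each with $L\leq r$, and at most $d$ unit steps. A further use of the FKG inequality completes the proof.
\end{proof}

\subsection{The Case of Unlikely Disconnection}\label{sec:glue}

Let $n=n(r)$. Given $\alpha$, we call a connected component of $\V^r_\alpha\cap B_{5n}$ \emph{long} if its diameter is at least $n/2$. Let $\mathcal G$ be the event that
\begin{itemize}
\item[(i)] $B_r(z)\con\partial B_n(z)$ in $\V^r_\alpha$ for every $z\in B_{4n}$, and
\item[(ii)] all the long components that meet $B_{2n}$ are connected to each other in $\V^r_{\alpha-1/r}\cap B_{5n}$.
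\end{itemize}

\begin{lemma}\label{lem:glue}
If $r$ is large, $\alpha\in[1,\alpha_0]$ and $(r,\alpha)$ is crossing, then $\p(\mathcal G)\geq1-Cn^{-d}$.
\end{lemma}

\begin{proof}
All loops in this proof have length at most $r$. Since $\V^r_\alpha\supset\V_\alpha$, property (i) fails with probability at most $Cn^{-d}$.

\emph{Good sites.} Let $R=r^{d+2}$ and $K=\lceil C_1\log r\rceil$. Call $z$ \emph{good} if any two sites of $B_{r+1}(z)$ can be connected by a vacant path in $B_{2r+2}(z)$ after deleting at most $K$ of the loops present at level $\alpha$. We apply Lemma~\ref{lem:delete} with
\[
\vartheta=\inf_{0<t\leq1}\frac{1-\e^{-\alpha_1t}}{1-\e^{-\alpha_0t}}>1.
\]
By Lemma~\ref{lem:two} and a union bound, a site is bad with probability at most $|B_{r+1}|^2(r+1)^{C_0}\vartheta^{-K}$. We choose $C_1$ so that this is at most $1/(\e|B_R|)$.

Whether $z$ is good depends only on loops contained in $B_{3r}(z)$. If a box of radius $R$ contains $R/2$ bad sites, then it contains $r$ bad sites at mutual distances greater than $6r$. This has probability at most $\e^{-r}$. So, outside an event of probability $Cn^{-d}$, property (i) holds and $B_R(z)$ contains fewer than $R/2$ bad sites for every $z\in B_{4n}$. We fix such a configuration at level $\alpha$.

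\emph{Contacts.} Let $J=\lceil\log_2|B_{5n}|\rceil$, $w=\lfloor n/J\rfloor$ and $\Lambda_i=B_{3n-iw}$ for $0\leq i\leq J$. An \emph{$i$-class} is a component of $\V^r_{\alpha-i/r^2}\cap B_{5n}$. We say that it is \emph{rooted} in a set if it contains a long component that meets this set. A site $z$ is a \emph{contact} of an $i$-class $\mathcal C$ if $B_{r+1}(z)$ meets a long component inside $\mathcal C$ and a long component outside $\mathcal C$.

By (i), every $B_r(v)$ with $v\in B_{4n}$ meets a long component. Consequently every path in $B_{4n}$ from a long component inside $\mathcal C$ to a long component outside $\mathcal C$ contains a contact, namely its last site $v$ for which $B_r(v)$ meets a long component inside $\mathcal C$. If $z\in B_{3n}$ is a contact and $r+1\leq j\leq n/4$, then both of its long components meet the connected set $\partial B_j(z)$. Each of these spheres therefore contains a contact too.

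\emph{Halving.} Let $T_i$ be the number of $i$-classes rooted in $\Lambda_i$. Suppose that at least two $i$-classes are rooted in $\Lambda_{i+1}$, and let $\mathcal C$ be one of them. Then $\mathcal C$ has a contact $z\in\Lambda_{i+1}$, and hence a contact $z_j\in\partial B_{3Rj}(z)$ for each $1\leq j\leq w/(6R)$. Each $B_R(z_j)$ contains more than $R/2$ contacts, and so contains a good contact $z_j'$. These are at mutual distances at least $R$, and $B_{r+1}(z_j')\subset\Lambda_i$. We thus have $\lfloor w/(6R)\rfloor$ disjoint sets of at most $K$ loops, such that deleting any one of the sets joins $\mathcal C$ to another $i$-class rooted in $\Lambda_i$.

When the level is lowered by $r^{-2}$, the present loops disappear independently, each with conditional probability at least $cr^{-2}$. We have $(cr^{-2})^K\geq\exp(-C\log^2r)$. So the conditional probability that $\mathcal C$ is not joined to such a class is at most $\exp(-\sqrt n)$. If all these mergers occur, then every $(i+1)$-class rooted in $\Lambda_{i+1}$ contains two of the classes counted by $T_i$.

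It follows that $T_{i+1}\leq\max\{1,T_i/2\}$ for all $i<J$, outside an event of probability $J|B_{5n}|\exp(-\sqrt n)$. In that case $T_J\leq1$. Since $\Lambda_J\supset B_{2n}$ and $J/r^2\leq1/r$, property (ii) holds.
\end{proof}

\begin{lemma}\label{lem:step}
Let $r$ be large, let $\alpha\in[1+r^{-1/22},\alpha_0]$, and suppose that $(r,\alpha)$ is crossing. Set $n=n(r)$, $r'=n^2$ and $\alpha'=\alpha-r^{-1/22}$. Then $(r',\alpha')$ is crossing and
\[
\theta_{n(r')}(\alpha')\geq\theta_n(\alpha)-2/n.
\]
\end{lemma}

\begin{proof}
Call $v\in\Z^2\times\{0\}^{d-2}$ open if the translate of $\mathcal G$ by $nv$ occurs. This defines an $11$-dependent planar site percolation in which a site is closed with probability at most $Cn^{-d}$. By a Peierls argument, the origin is in an infinite open cluster with probability at least $1-1/n$, and some site within distance $n-1$ of the origin is in one with probability at least $1-\e^{-n}$.

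If $v$ and $v'$ are neighbours and open, then a vacant crossing from $B_r(nv)$ to $\partial B_n(nv)$ belongs to a long component for both of them. An infinite open cluster therefore yields an infinite cluster of $\V^r_{\alpha-1/r}$ that contains all such crossings. Hence
\[
\theta^r(\alpha-1/r)\geq\theta_n(\alpha)-1/n,\qquad
\p\left(B_{r'}\ncon\infty\text{ in }\V^r_{\alpha-1/r}\right)\leq\e^{-n}.
\]
We now apply \eqref{eq:tr2} at intensity $\alpha'$ with $L=r$ and $Q=B_{n(r')}$, noting that $\alpha'+4d^2r^{-1/21}\leq\alpha-1/r$. Since $\log n(r')\leq C\log^9r$, the error term and $\e^{-n}$ are both at most $\frac12n(r')^{-2d}$. Both claims follow.
\end{proof}

\begin{proposition}\label{prop:caseA}
If $(r,\alpha_0)$ is crossing for infinitely many $r$, then $\alpha_*\geq\alpha_0$.
\end{proposition}

\begin{proof}
Let $0<\varepsilon<\alpha_0-1$. We start from a crossing pair $(r_0,\alpha_0)$ and iterate Lemma~\ref{lem:step} along $r_{j+1}=n(r_j)^2$. If $r_0$ is large, the intensity decreases by less than $\varepsilon$ in total, and we obtain
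\[
\theta(\alpha_0-\varepsilon)\geq\theta_{n(r_0)}(\alpha_0)-4/n(r_0).
\]
Some site of $B_{r_0}$ is connected to $\partial B_{n(r_0)}$ in $\V_{\alpha_0}$ with probability at least $1/(2|B_{r_0}|)$. By Lemma~\ref{lem:two} and the FKG inequality, $\theta_{n(r_0)}(\alpha_0)\geq r_0^{-C}$. The right-hand side above is therefore positive for large $r_0$.
\end{proof}

\subsection{The Case of Likely Disconnection}\label{sec:interp}

We now suppose that $(r,\alpha_0)$ is crossing for only finitely many $r$. Fix $h>0$ with $\alpha_0+2h+12d^2h\leq\alpha_1$. Let $A_N=\{0\con\partial B_N\}$ and
\[
\Theta_N(\alpha,t,L):=\p(\V^L_\alpha\cap\Hs_t\in A_N).
\]
The next lemma halves the maximal loop length. It is important that it has no additive error, since $N$ may be arbitrarily large compared with $L$.

\begin{lemma}\label{lem:halve}
For large $L$, and all $N>2n(2L)$, $\alpha\in[\alpha_0,\alpha_0+h]$ and $t\in[h,2h]$,
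\[
\Theta_N(\alpha,t,2L)\geq\Theta_N\left(\alpha+L^{-1/22},\,t+L^{-1/22},\,L\right).
\]
\end{lemma}

\begin{proof}
Let $n=n(2L)$, $p=|B_{2L}|\exp(-L^{1/21})$ and $\delta=4pn^{2d}$. For $z\in L\Z^d$, let $\mathcal S_z$ be the set of loops with length in $(L,2L]$ whose lexicographically smallest site lies in $z+[0,L)^d$. These loops are contained in $Q=B_{2L}(z)$. We start from the obstacle model $\V^{2L}_\alpha\cap\Hs_t$. For each $z\in L\Z^d\cap B_{N+2L}$ in turn, we perform two operations.
\begin{itemize}
\item[(a)] Set the rates of the loops in $\mathcal S_z$ to zero, and add $L^{-1/21}$ to the rate of each hole in $Q$.
\item[(b)] Multiply the rates of all the obstacles that meet $B_n(z)$ by $1+\delta$.
\end{itemize}
A site is affected by (a) at most $5^d$ times, and an obstacle by (b) at most $(3n)^d$ times. For large $L$, every loop rate therefore stays below $(\alpha+L^{-1/22})\mu(\ell)$ and every hole rate stays below $t+L^{-1/22}$. At the end no loop longer than $L$ that meets $B_N$ has positive rate. It thus suffices to show that (a) followed by (b) never increases the probability of $A_N$.

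\emph{Two bounds for the intermediate models.} Let $\V$ be the vacant set of any of these models. By \eqref{eq:dimer} we have $\V\succeq\V_{\alpha_1}$, so Lemma~\ref{lem:two} gives
\begin{equation}\label{eq:cheapcon}
\p(x\con y\text{ in }\V\cap B_n(z))\geq(2L)^{-C_0}\qquad\text{for }x,y\in Q.
\end{equation}
We also have $\V^L_{\alpha_0}\cap\Hs_h\succeq\V$. Since $(2L,\alpha_0)$ is not crossing, \eqref{eq:tr1} gives
\begin{equation}\label{eq:cheapdis}
\p(Q\ncon\partial B_n(z)\text{ in }\V)\geq n^{-2d}-|B_n|\exp(-L^{1/21})\geq\tfrac12n^{-2d}.
\end{equation}

\emph{The effect of (a).} Define the event
\[
\mathrm{Piv}:=\{\V\cup Q\in A_N,\ \V\setminus Q\notin A_N\}.
\]
It does not depend on obstacles contained in $Q$, so (a) does not change its probability. We split off a soup of intensity one from the loops in $Q$ of length at most $L$, and condition on all the obstacles other than this soup and $\mathcal S_z$. The indicator of $A_N$ is then an increasing function of the subset of $Q$ that the remaining loops leave vacant, and this function is constant unless $\mathrm{Piv}$ occurs. By Theorem~\ref{thm:long} with $D=Q$ and $k=\lceil\alpha_1\rceil$, operation (a) increases $\p(A_N)$ by at most $p\,\p(\mathrm{Piv})$.

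\emph{The effect of (b).} In the model obtained after (a), condition on the obstacles that do not meet $B_n(z)$. Let $\varphi$ and $\pi$ be the conditional probabilities of $A_N$ and $\mathrm{Piv}$. The conditioning does not affect \eqref{eq:cheapcon} or \eqref{eq:cheapdis}.

On $\mathrm{Piv}$ there exist $x,y\in Q$ such that $0\con x$ in $\V\cup\{x\}$ and $y\con\partial B_N$ in $\V\cup\{y\}$. For some pair $x,y$ this increasing event has conditional probability at least $\pi|Q|^{-2}$, and together with $x\con y$ it implies $A_N$. The FKG inequality and \eqref{eq:cheapcon} give
\[
\varphi\geq\pi|Q|^{-2}(2L)^{-C_0}\geq\tfrac12\pi n^{-2d}.
\]
On the other hand, $\mathrm{Piv}$ implies the decreasing event $\{\V\setminus Q\notin A_N\}$. Since $N>2n$, this event and $\{Q\ncon\partial B_n(z)\}$ together exclude $A_N$. The FKG inequality and \eqref{eq:cheapdis} give $1-\varphi\geq\frac12\pi n^{-2d}$.

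Hence $\varphi(1-\varphi)\geq\frac14\pi n^{-2d}$. By \eqref{eq:raise}, operation (b) decreases $\varphi$ by at least $\delta\varphi(1-\varphi)\geq p\pi$. It therefore decreases $\p(A_N)$ by at least $p\,\p(\mathrm{Piv})$, which compensates for (a).
\end{proof}

\begin{proposition}\label{prop:caseB}
If $(r,\alpha_0)$ is crossing for only finitely many $r$, then $\theta(\alpha_0)>0$.
\end{proposition}

\begin{proof}
Choose $L_0$ so large that Lemma~\ref{lem:halve} holds for $L\geq L_0$ and $\sum_{j\geq0}(2^jL_0)^{-1/22}\leq h$. For large $N$, let $L_N$ be the largest number of the form $2^jL_0$ with $2n(L_N)<N$. Then $\log L_N\geq c(\log N)^{1/3}$, so the error in \eqref{eq:tr1} with $Q=B_N$ and $L=L_N$ tends to zero. Repeated use of Lemma~\ref{lem:halve}, followed by \eqref{eq:dimer}, gives
\[
\theta_N(\alpha_0)+o(1)\geq\Theta_N(\alpha_0,h,L_N)\geq\Theta_N(\alpha_0+h,2h,L_0)\geq\theta^{L_0}(\alpha_1).
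\]
The right-hand side is positive because $\alpha_1<\alpha_\infty\leq\alpha_*^{L_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Propositions~\ref{prop:caseA} and \ref{prop:caseB} show that $\alpha_*\geq\alpha_0$ for every $\alpha_0\in(1,\alpha_\infty)$. The inequality $\alpha_*\leq\alpha_\infty$ always holds.
\end{proof}

\section{Critical Intensity Lower Bound}\label{sec:lower}

Here we prove Theorem~\ref{thm:lower} by a second moment argument for oriented paths in $\Z^4\subset\Z^d$. We first bound the mass of the loops through two given sites, and then the time that two oriented walks spend close to each other. Throughout, $d\geq4$ and
\[
w(z):=(|z|^2+2)^{-2}.
\]

\subsection{Loop Estimates}

Let $m(z)$ be the $\mu$-mass of the loops that visit both $0$ and $z$. Let $G(z)$ be the Green function of $\Z^d$, and let $g(z)=G(z)/G(0)$ be the probability of hitting $z$ from $0$. By \eqref{eq:det},
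\[
m(0)=\log G(0)=-\log(1-g(e_1)),\qquad m(z)=-\log(1-g(z)^2)\quad\text{for }z\neq0.
\]
Projecting the walk onto fewer coordinates shows that, for fixed $z$, both $g(z)$ and $m(z)$ are non-increasing in $d$.

We use the following classical values, which are accurate to $10^{-5}$. See \cite{HSS93,LW95} for their computation. They can also be obtained from the Bessel integral $G(z)=\int_0^\infty\e^{-t}\prod_iI_{z_i}(t/d)\dd t$. We list the non-zero coordinates of $z$, and note that $G(e_1)=G(0)-1$.
\[
\begin{array}{c|cccccc}
z&0&(1,1)&(2)&(1,1,1)&(2,1)&(3)\\\hline
d=4&1.23947&0.10172&0.06596&0.06187&0.04366&0.02629\\
d=5&1.15631&0.04741&0.02750&&&
\end{array}
\]
\[
\begin{array}{c|ccccc}
z&(1,1,1,1)&(2,1,1)&(2,2)&(3,1)&(4)\\\hline
d=4&0.04473&0.03346&0.02599&0.02177&0.01377
\end{array}
\]

\begin{lemma}\label{lem:m}
For $z\in\Z^4$, let $\epsilon(z)=\max\{m(z)-0.047\,w(z),0\}$. Then $\epsilon(z)=0$ if $|z|_1\geq4$, and
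\[
\begin{array}{llll}
\epsilon(0)\leq0.203,\quad&\epsilon(e_1)\leq0.0329,\quad&\sum_{|z|_1\geq2}\epsilon(z)\leq0.138\quad&\text{if }d=4,\\[3pt]
\epsilon(0)\leq0.134,&\epsilon(e_1)\leq0.0133,&\sum_{|z|_1\geq2}\epsilon(z)=0&\text{if }d\geq5.
\end{array}
\]
Moreover, $m(z)$ is at most $0.2147$, $0.0381$, $0.0068$ and $0.0025$ when $|z|_1$ is at least $0$, $1$, $2$ and $3$ respectively.
\end{lemma}

\begin{proof}
We first check that $(|z|^2+2)^{-1}$ is superharmonic on $\Z^d$. With $b=|z|^2+3$, its average over the neighbours of $z$ is
\[
\frac1d\sum_{i=1}^d\frac b{b^2-4z_i^2}\leq\frac1b+\frac{4|z|^2}{d\,b\,(b^2-4|z|^2)}\leq\frac1b+\frac1{b(b-1)}=\frac1{b-1}.
\]
Here we used $d\geq4$ and $b^2-4|z|^2=|z|^2(b-1)+9$.

By the table, $g(z)\leq0.2166/(|z|^2+2)$ on $\{|z|_1=4\}$ when $d=4$, and on $\{|z|_1=2\}$ when $d=5$. Since $g$ is harmonic off the origin and tends to zero, the maximum principle extends this bound to the exterior of these spheres. There $g^2\leq0.0017$, so $m\leq g^2/(1-g^2)\leq0.047\,w$.

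The remaining claims follow from the table and the monotonicity in $d$. In the sum for $d=4$, the types $(1,1)$, $(2)$, $(1,1,1)$, $(2,1)$ and $(3)$ occur $24$, $8$, $32$, $48$ and $8$ times.
\end{proof}

\subsection{Oriented Walk Estimates}

Let $\gamma$ and $\gamma'$ be independent walks from the origin with steps uniform on $\{e_1,\dots,e_4\}$, and let
\[
u(z):=\sum_{i,j\geq1}\p(\gamma_i-\gamma'_j=z).
\]
Note that $u(z)=u(-z)$. We call $z_1+\dots+z_4$ the \emph{level} of $z$, and write $b_k=2+k^2/4$. If $z$ has level $k$, then $|z|^2+2=|z^\perp|^2+b_k$, where $z^\perp$ is the projection of $z$ onto the hyperplane $\Pi\subset\R^4$ of level zero.

\begin{lemma}\label{lem:u}
We have $u(0)\leq0.793$, $u(e_1)\leq0.543$, and $u(z)\leq0.502$ for $|z|_1\geq2$. Moreover,
\[
\sum_{z\in\Z^4}w(z)u(z)\leq12.75.
\]
\end{lemma}

\begin{proof}
The difference $\gamma_j-\gamma_j'$ is a simple random walk on the face-centred cubic lattice with holding probability $1/4$. Let $\Gamma(y)=\sum_{j\geq1}\p(\gamma_j-\gamma'_j=y)$. Watson's integral \cite{Wat39} gives $1+\Gamma(0)=\frac43\cdot1.34466\ldots$, so $\Gamma(0)\leq0.7929$. At a neighbour of the origin $\Gamma$ equals $\Gamma(0)-\frac13$, and by the maximum principle this bounds $\Gamma(y)$ for all $y\neq0$. If $z$ has level $k\geq0$, then
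\[
u(z)=\E[\Gamma(z-\gamma_k)]\leq\Gamma(0)-\tfrac13+\tfrac13\p(\gamma_k=z).
\]
The last probability is $1/4$ for $z=e_1$ and at most $1/8$ for $|z|_1\geq2$. This gives the first three bounds.

For the sum, let $\xi$ be a step of the difference walk and let $\lambda\in\Pi$. Then
\begin{equation}\label{eq:subg}
\E[\e^{\lambda\cdot\xi}]=\frac14+\frac18\sum_{i<j}\cosh(\lambda_i-\lambda_j)\leq\e^{|\lambda|^2/4}.
\end{equation}
To see this, note that $\sum_{i<j}(\lambda_i-\lambda_j)^2=4|\lambda|^2$. Since $\lambda_i^2\leq\frac34|\lambda|^2$, we also have
\[
\sum_{i<j}(\lambda_i-\lambda_j)^4=4\sum_i\lambda_i^4+3|\lambda|^4\leq6|\lambda|^4.
\]
As $(\lambda_i-\lambda_j)^2\leq2|\lambda|^2$, the term of order $2l\geq4$ on the left of \eqref{eq:subg} is at most $\frac34\,2^{l-2}|\lambda|^{2l}/(2l)!$. This is at most $4^{-l}|\lambda|^{2l}/l!$, as required.

Let $f_t(y)=\e^{-t|y|^2}$ on $\Pi$ and let $a(t)=\frac14+\frac34\e^{-2t}$. With $\chi=\E[\e^{2ty\cdot\xi}\mid\xi\neq0]\geq1$, the bound \eqref{eq:subg} gives
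\begin{equation}\label{eq:rec}
\E[f_t(y+\xi)]=f_t(y)\left(\tfrac14+\tfrac34\e^{-2t}\chi\right)\leq f_t(y)\,a(t)\left(\tfrac14+\tfrac34\chi\right)\leq a(t)f_{t-t^2}(y).
\end{equation}
Define $H_l(t)=\sup_{y\in\Pi}\sum_{j=1}^l\E[f_t(y+\gamma_j-\gamma'_j)]$. By \eqref{eq:rec}, $H_l(t)\leq a(t)(1+H_{l-1}(t-t^2))$ for $t<1$. For $0<t\leq\frac12$ we have
\[
a(t)\left(3+\frac2{t(1-t)}\right)\leq\frac2t+2.
\]
Indeed, this is equivalent to $\e^{2t}(6-3t-5t^2)\geq6+9t-9t^2$. Replacing $\e^{2t}$ by $1+2t+2t^2+\frac43t^3$ leaves the difference $t^2(10-8t-14t^2-\frac{20}3t^3)\geq0$. By induction, $H_l(t)\leq2/t+2$ for $t\leq\frac12$, and by monotonicity $H_l(t)\leq6$ for $t\geq\frac12$.

Now $(|y|^2+b)^{-2}=\int_0^\infty t\e^{-tb}f_t(y)\dd t$. Conditioning on the $|k|$ additional steps of one of the walks, we see that level $k$ contributes at most
\[
\int_0^\infty\e^{-tb_k}\left(2+2t+\max\{4t-2,0\}\right)\dd t=\frac2{b_k}+\frac{2+4\e^{-b_k/2}}{b_k^2}\leq\frac2{b_k}+\frac{3.472}{b_k^2}
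\]
to $\sum_zw(z)u(z)$. The identity $\sum_{k\in\Z}(k^2+x^2)^{-1}=\pi\coth(\pi x)/x$ and its derivative give $\sum_kb_k^{-1}\leq4.443$ and $\sum_kb_k^{-2}\leq1.111$. This proves the last claim.
\end{proof}

\subsection{Second Moment Bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $Y_n$ be the $\mu$-mass of the loops that meet both $\gamma[0,n]$ and $\gamma'[0,n]$. The average over $\gamma$ of $\Id_{\{\gamma[0,n]\subset\V_\alpha\}}/\p(\gamma[0,n]\subset\V_\alpha\mid\gamma)$ has mean one and second moment $\E[\e^{\alpha Y_n}]$. It therefore suffices to bound $\E[\e^{\alpha Y_n}]$ uniformly in $n$ for some $\alpha>1$. Let $(\mathcal F_n)$ be the filtration of the two walks. We claim that for all $n\geq0$,
\begin{equation}\label{eq:claim}
Y_{n+1}-Y_n\leq0.2147,\qquad\E[Y_\infty-Y_n\mid\mathcal F_n]\leq0.872.
\end{equation}
A loop counted by $Y_\infty-Y_n$ either meets both walks after time $n$, or meets one of them after time $n$ and the other by time $n$. We bound these two contributions in turn.

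\emph{Both walks after time $n$.} Let $h_\ell(x)$ be the probability that the walk started at $x$ meets $\ell$ at a positive time. By the Cauchy--Schwarz inequality and translation invariance, the conditional expectation of this contribution is at most
\[
\sum_\ell\mu(\ell)h_\ell(\gamma_n)h_\ell(\gamma'_n)\leq\sum_\ell\mu(\ell)h_\ell(0)^2.
\]
Let $\phi^\pm_\ell(z)=\frac14\Id_{\{z\in\ell\}}\#\{i\leq4\colon z\pm e_i\notin\ell\}$. Considering the last visit to $\ell$ gives $h_\ell(0)\leq\sum_{i\geq1}\E[\phi^+_\ell(\gamma_i)]$. We square this and use
\[
\phi^+_\ell(z)\phi^+_\ell(z')\leq\tfrac12\left(\phi^+_\ell(z)^2+\phi^+_\ell(z')^2\right)\Id_{\{z,z'\in\ell\}}.
\]
By translation invariance, and then the invariance of $\mu$ and $u$ under $z\mapsto-z$,
\[
\sum_\ell\mu(\ell)h_\ell(0)^2\leq\sum_zu(z)\sum_{\ell\ni z}\mu(\ell)\,\phi^+_\ell(0)^2=\sum_zu(z)\sum_{\ell\ni z}\mu(\ell)\,\frac{\phi^+_\ell(0)^2+\phi^-_\ell(0)^2}2.
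\]
The last fraction vanishes unless $0\in\ell$, and it is at most $1$. If $d=4$, a loop through $0$ visits one of the sites $\pm e_i$, so the fraction is at most $\frac12(1+\frac9{16})=\frac{25}{32}$. By Lemmas~\ref{lem:m} and \ref{lem:u}, the contribution is at most
\begin{align*}
\tfrac{25}{32}\left(0.047\cdot12.75+0.203\cdot0.793+8\cdot0.0329\cdot0.543+0.138\cdot0.502\right)&\leq0.765&&\text{if }d=4,\\
0.047\cdot12.75+0.134\cdot0.793+8\cdot0.0133\cdot0.543&\leq0.765&&\text{if }d\geq5.
\end{align*}

\emph{One walk after time $n$.} Consider the loops through $\gamma_i$ and $\gamma_j'$ with $j\leq n<i$. There are at most $k$ such pairs with $i-j=k$. Let $m_k$ be the maximum of $m$ on level $k$. By Lemma~\ref{lem:m} and the bound $\sum_{k\geq4}kb_k^{-2}\leq\frac19+\frac13$,
\[
\sum_{k\geq2}km_k\leq2\cdot0.0068+3\cdot0.0025+0.047\cdot\tfrac49\leq0.042.
\]
It remains to treat the pair $(i,j)=(n+1,n)$. If $\gamma_n=\gamma_n'$, then its loops are already counted by $Y_n$. Otherwise at most one of the four choices of $\gamma_{n+1}$ is adjacent to $\gamma'_n$, and the others are at $\ell^1$-distance at least $3$. So this pair contributes at most $\frac14(0.0381+3\cdot0.0025)=0.0114$ in conditional expectation. Allowing for the exchange of $\gamma$ and $\gamma'$, the total is at most $0.107$. This proves the second bound in \eqref{eq:claim}.

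For the first bound, if $\gamma_{n+1}=\gamma'_{n+1}$ then every newly counted loop visits this site, and $Y_{n+1}-Y_n\leq m(0)\leq0.2147$. Otherwise $Y_{n+1}-Y_n\leq0.0068+2\sum_{k\geq1}m_k\leq0.17$.

Finally, let $\psi_j=\e^{\alpha(Y_j-Y_{j-1})}-1$. We have $(\e^{0.2147}-1)/0.2147<1.116$. So for some $\alpha>1$, convexity and \eqref{eq:claim} give $\psi_j\leq1.12\,(Y_j-Y_{j-1})$, and hence $\E[\sum_{j>n}\ps_j\mid\mathcal F_n]\leq0.98$ for all $n\geq0$. We expand the product and condition successively, as in Khas'minskii's lemma, to get
\[
\E[\e^{\alpha(Y_n-Y_0)}]=\sum_{l\geq0}\ \sum_{1\leq j_1<\dots<j_l\leq n}\E[\psi_{j_1}\cdots\psi_{j_l}]\leq\sum_{l\geq0}0.98^l.
\]
Since $Y_0=m(0)$, this is the required uniform bound.
\end{proof}

\section{Exponential Decay Proof}\label{sec:decay}

It remains to treat the truncated model. It has finite range, and the argument of \cite{DRT19} applies. In the next lemma the constants may depend on $L$.

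\begin{lemma}\label{lem:finite}
If $\alpha>\alpha_*^L$, then there exists $c>0$ such that $\theta_n^L(\alpha)\leq\e^{-cn}$ for all $n\geq1$.
\end{lemma}

\begin{proof}
We work on a compact interval of positive intensities, and write $S_n=\sum_{j=0}^{n-1}\theta^L_j$. Choose $k$ uniformly in $\{1,\dots,n\}$ and explore the vacant cluster of $\partial B_k$ inside $B_n$. To examine a site, we query the presence of all the loops of length at most $L$ through it. This determines whether $0\con\partial B_n$. A loop is queried only if it meets $\partial B_k$ or is adjacent to a site of $B_n$ connected to $\partial B_k$. Averaging over $k$, this has probability at most $CS_n/n$.

The OSSS inequality \cite{OSSS05} bounds the variance of a Boolean function of independent coordinates by a sum over the coordinates. Each term is the probability that the coordinate is queried, multiplied by the probability that resampling it changes the function. For the loop $\ell$ the latter is at most $2\alpha\mu(\ell)\e^{-\alpha\mu(\ell)}\p(\ell\text{ is pivotal})$. By Russo's formula these terms sum to $-2\alpha\,\mathrm d\theta_n^L/\mathrm d\alpha$. Since $1-\theta_n^L\geq c$, we obtain
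\[
-\frac{\mathrm d\theta_n^L}{\mathrm d\alpha}\geq c\,\frac n{S_n}\,\theta_n^L.
\]
By \cite[Lemma~3.1]{DRT19}, a convergent sequence of bounded decreasing functions satisfying this inequality has a threshold above which it decays exponentially in $n$ and below which its limit is positive. This threshold must be $\alpha_*^L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Theorem~\ref{thm:local} gives $\alpha_\infty\leq\max\{\alpha_*,1\}$ for all $d\geq3$, and by Theorem~\ref{thm:lower} the right-hand side equals $\alpha_*$ for $d\geq4$. In both cases of the theorem we therefore have $\alpha>\alpha_\infty$, and so $\alpha>\alpha_*^L$ for some $L$. Since $\theta_n(\alpha)\leq\theta_n^L(\alpha)$, the result follows from Lemma~\ref{lem:finite}.
\end{proof}

\end{document}
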